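\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{blankcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\PP{{\mathbf P}}
\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Gm{{\mathbb G_m}}
\def\Oc{{\mathcal O}}
\def\Xc{{\mathcal X}}
\def\Zc{{\mathcal Z}}
\def\Lc{{\mathcal L}}
\def\Ec{{\mathcal E}}
\def\Fc{{\mathcal F}}
\def\Cc{{\mathcal C}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Dlog}{Dlog}

\title{Limits of surfaces of prime degree and the moduli of septics}
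\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We work over $\CC$. For $d\ge 5$, a degree $d$ surface in $\PP^3$ with at worst du Val singularities is the canonical model of a surface of general type. These surfaces form an irreducible locus $P_d$ in Gieseker's moduli space of canonical models.

\medskip
\noindent\textbf{Question.} \textit{For which $d$ is $P_d$ closed in the moduli space?}
\medskip

If $d$ is composite then $P_d$ is not closed, because of Mori's degenerations to cyclic covers \cite{Mori}. Horikawa \cite{Horikawa} proved that $P_5$ is not closed either, and Griffin \cite{Griffin} found equations for the degeneration. More is known in the neighboring dimensions. Mori asked whether a smooth limit of prime degree hypersurfaces of dimension at least 3 must be a hypersurface. Ottem and Schreieder \cite{OS} proved this for quintics and for septic threefolds. For curves, DeVleming and Stapleton \cite{DS} constructed nonplanar smooth limits in every Markov degree greater than 2, and proved that there are none in degree 7. Cones over the surfaces they use give further degenerations in higher dimension \cite{DLT}.

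Our first result shows that the answer is negative for most primes.

\begin{maintheorem}\label{A}
Let $d=a^2s+\delta$, where $s\ge1$, $\delta\in\{1,2\}$ and $a>\delta$. Then smooth surfaces of degree $d$ specialize to a canonical model that is not in $P_d$.
\end{maintheorem}

The values $a=2,3,5$ already account for a set of primes of density $7/10$. Among them are $5$, $11$, $13$, $17$ and $19$. Our main theorem concerns the prime missing from this list.

\begin{maintheorem}\label{B}
A canonical model that is a limit of smooth septic surfaces is a septic surface in $\PP^3$. Moreover, $P_7$ is a connected component of the moduli space.
\end{maintheorem}

To our knowledge, no $P_d$ was previously known to be closed. The theorem fills the gap between the results on septic curves and septic threefolds, and it determines the whole deformation class of a septic.

\begin{blankcorollary}
A smooth surface is deformation equivalent to a smooth septic if and only if it is the minimal resolution of a septic with at worst du Val singularities.
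\end{blankcorollary}

\begin{blankcorollary}
For $5\le d\le 22$, the locus $P_d$ is closed if and only if $d=7$.
\end{blankcorollary}

The theorems in \cite{OS} come from numerical characterizations of hypersurfaces. For septic surfaces the usual numerical invariants are not enough. Example~\ref{fake} is a minimal surface with $K=3L$ and the same values of $L^2$, $p_g$, $q$, $h^0(L)$ and $h^0(2L)$ as a septic, on which $|L|$ is composed with a pencil of trigonal curves.

Finally, we show that nonplanar smooth limits of plane curves cannot be used to answer Mori's question negatively, whatever the prime. The case of quintics is contained in \cite{OS}.

\begin{maintheorem}\label{C}
Let $X$ be a smooth projective limit of hypersurfaces of prime degree and dimension $n\ge3$. If $n-1$ limits of hyperplane sections intersect in a smooth curve on $X$, then $X$ is a hypersurface.
\end{maintheorem}

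In \S\ref{sec:examples} we prove Theorem~\ref{A}, with equations modeled on Tono's unicuspidal plane curves of degree $a^2s+1$ \cite{Tono}. In \S\ref{sec:conormal} we show that the conormal sequence of a hypersurface has a nonsplit limit. This is a deformation of negative weight of the affine cone, in the sense of Pinkham \cite{Pinkham}.

In \S\ref{sec:cases} we sort the possible limits of septics by the behavior of the hyperplane class, in the manner of Horikawa and of Ottem and Schreieder. One case is excluded by the theorem of DeVleming and Stapleton, and most of the others by counting the fixed points of an involution. The trigonal pencils survive every one of these tests. In \S\ref{sec:trigonal} we exclude them by splitting the sequence from \S\ref{sec:conormal}. Theorem~\ref{C} is proved in \S\ref{sec:curves}.

\medskip
\noindent\textbf{Remark.} We do not settle Mori's question. Theorem~\ref{C} leaves open the limits all of whose linear curve sections are singular. For surfaces, the first degree we cannot decide is 23.

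\medskip
\noindent\textbf{Question.} \textit{Is $P_d$ closed for infinitely many $d$?}

\section{Limits that are not surfaces in projective three-space}\label{sec:examples}

Here we prove Theorem~\ref{A}. The limit will be a degree $a$ cyclic cover of a divisor in the cone over a surface of degree $a$.

Give the coordinates $x_0,\dots,x_3,c$ of $\AA^5$ the weights $1,1,1,1,a$. Choose general weighted forms
\[
h,\ k,\ \alpha,\ \beta,\ G\qquad\text{of degrees}\qquad \delta,\ \ a-\delta,\ \ as,\ \ a(s-1)+\delta+1,\ \ d.
\]
Set
\[
f=x_0^a-hk,\qquad F=\frac{(\alpha x_0+\beta k)^a-\alpha^af}{k}.
\]
Then $F$ is a polynomial of degree $d$. Consider the complete intersection
\[
\Zc=(f-t^ac=F-t^aG=0)\subset \AA^5\times\AA^1_t .
\]
For $t\neq0$ we can eliminate $c$. After shrinking the base around $0$, each fiber with $t\ne0$ is the cone over a smooth surface of degree $d$. The rational function $z=(\alpha x_0+\beta k)/t$ has weight $as+1$ and is integral over $\Zc$, because
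\begin{equation}\label{cover}
z^a=c\alpha^a+kG.
\end{equation}

To describe the central fiber of the normalization, first regard $x_0,h,k,\alpha,\beta,c,G$ as independent coordinates on $\AA^7$. On $(f=0)$ we can write $(k,h,x_0)=(\eta^a,\zeta^a,\eta\zeta)$, and then $F=(\alpha\zeta+\beta\eta^{a-1})^a$. So $(f=F=0)$ is irreducible of dimension 5. Let $\Lambda$ be the normalization of the cover of its reduction defined by \eqref{cover}.

\begin{lemma}\label{key}
Outside a closed subset of codimension $3$, the variety $\Lambda$ is smooth or has transverse $A_{a-2}$ singularities. Its canonical sheaf is generated by
\[
\omega=\alpha^{-a-1}\,d\alpha\wedge d\beta\wedge dk\wedge dG\wedge dz.
\]
\end{lemma}

\begin{proof}
There are three smooth charts.
\begin{enumerate}
\item Where $\alpha\ne0$, the coordinates are $\alpha,\beta,k,G,z$. We have $x_0=-\beta k/\alpha$ and $h=(-\beta/\alpha)^ak^{a-1}$, and \eqref{cover} determines $c$.
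\item Where $k\ne0$, the coordinates are $\alpha,x_0,k,c,z$. We have $\beta=-\alpha x_0/k$ and $h=x_0^a/k$, and \eqref{cover} determines $G$.
\item Where $h\ne 0$, the coordinates are $x_0,h,\beta,c$ and $w=z/x_0$. We have $k=x_0^a/h$ and $\alpha=-\beta x_0^{a-1}/h$, and $G$ is determined by $w^a=c(-\beta/h)^ax_0^{a(a-2)}+G/h$.
\end{enumerate}
Substituting shows that $\omega$ is a unit times the coordinate volume form in each chart. The complement $(\alpha=k=h=0)$ has codimension 2, so $\omega$ is a generator.

Over $(\beta G\neq0)$, consider the smooth hypersurface $w^a=c\beta^ap^{a(a-2)}+rG$, with coordinates $p,w,\beta,c,G$. The formulas
\[
\alpha=\beta p^{a-1},\quad k=p^ar,\quad x_0=-pr,\quad h=(-1)^ar^{a-1},\quad z=pw
\]
define a finite map of degree $a-1$ to $\Lambda$. It is the quotient by $\mu_{a-1}$ acting on $(p,r,w)$ with weights $(1,-1,-1)$. This gives $A_{a-2}$ singularities, and what remains has codimension 3.
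\end{proof}

Let $\widehat X$ be the pullback of $\Lambda\to\AA^7$ along the map $\AA^5\setminus0\to\AA^7$ given by our forms.

\begin{lemma}\label{limit}
The group $\Gm$ acts freely on $\widehat X$. The quotient $X$ is an irreducible surface with at worst du Val singularities, and $\omega_X\cong\Oc_X(d-4)$.
\end{lemma}

\begin{proof}
Over the $c$-axis both $c$ and $z$ are nonzero, and their weights are coprime. Elsewhere some $x_i$ is nonzero. So the action is free.

Away from the $c$-axis each of the seven forms is a general member of a base point free system. (For $x_0$ and $c$ this holds after a change of coordinates.) Bertini's theorem and Lemma~\ref{key} show that $X$ has at worst $A_{a-2}$ singularities there.

Near the $c$-axis we are in chart (1), and \eqref{cover} is \'etale. With $\gamma=\beta/\alpha$, the surface $X$ is locally
\[
(x_0+\gamma k=h-(-\gamma)^ak^{a-1}=0)\subset(\AA^4,0).
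\]
The first equation defines a smooth threefold. The second starts with a general form of degree $\delta$. So $X$ is smooth at this point if $\delta=1$ and has a node if $\delta=2$.

The open set $(k\neq0)$ is dense in $X$. It covers $(f=\alpha x_0+\beta k=0,\ k\ne0)$, which is integral by Bertini's theorem. The cover is irreducible because $c\alpha^a+kG$ has a simple zero along a curve. Lastly, by adjunction $\omega$ induces a generator of the canonical sheaf of $\widehat X$. Its weight is the weight of $\omega$, minus the sum of the weights of $\AA^7$, plus the sum of the weights of $\AA^5$. This equals $4-d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\Xc$ be the Proj of the normalization of $\Zc$. The central fiber of $\Zc$ is irreducible of multiplicity $a$, and $z$ generates an extension of degree $a$ of its function field. Hence $\Xc_0$ is irreducible and generically reduced, with normalization $X$. As in Lemma~\ref{limit}, $\Oc_\Xc(1)$ is a line bundle. Since $\Xc_0$ is irreducible, $\omega_\Xc\cong\Oc_\Xc(d-4)$ near $\Xc_0$. Comparing with $\omega_X$ shows that the different on $X$ is zero. By inversion of adjunction $(\Xc,\Xc_0)$ is plt, so $\Xc_0$ is normal \cite[Thms.~4.9, 4.16]{Kollar}. Thus $\Xc_0=X$.

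The minimal resolution of $X$ deforms to a smooth surface in $\PP^3$, so $\Pic(X)$ has no torsion. If $X$ were in $P_d$, its hyperplane bundle would therefore be $\Oc_X(1)$. This is impossible: the independent sections $x_0,\dots,x_3$ satisfy the equation $f=0$ of degree $a<d$.
\end{proof}

\section{The limit of the conormal sequence}\label{sec:conormal}

This section records what a limit inherits from the general fiber. Let $X$ be a canonical model in the closure of $P_7$. There is a flat family $\Xc\to T$ of canonical models over a smooth pointed curve, with central fiber $X$, which is a family of smooth septics in $\PP^3$ over $T\setminus0$. We shrink $T$ when convenient.

The threefold $\Xc$ has Gorenstein terminal singularities. If $H$ is the closure of a plane section, then $3H\sim K_{\Xc}$ because $X$ is irreducible. A $\QQ$-Cartier Weil divisor on such a threefold is Cartier \cite[Lem.~5.1]{Kawamata}. So $\Lc=\Oc(H)$ is a relatively ample line bundle.

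Let $S\to X$ be the minimal resolution, and write $L$ for $\Lc|_X$ and for its pullback to $S$. By simultaneous resolution \cite[Thm.~4.28]{KM}, $S$ is diffeomorphic to a smooth septic, so it is simply connected. Together with semicontinuity this gives
\begin{equation}\label{numerics}
K_S=3L,\quad L^2=7,\quad q=0,\quad p_g=20,\quad h^0(L)\ge4,\quad h^0(2L)\ge10.
\end{equation}

Let $\widehat\Omega$ be the sheaf on $X$ of $\Gm$-invariant K\"ahler differentials on the punctured cone over $(X,L)$. On the smooth locus it has rank 3 and determinant $\omega_X$. A section $s$ of $kL$ is a function on the cone, so it has a differential $ds\in H^0(\widehat\Omega(kL))$.

\begin{proposition}\label{extension}
There is an exact sequence
\[
0\to\Oc_X(-7L)\to\Ec\to\widehat\Omega\to0
\]
that does not split on the complement of any finite set. For $0\le k\le 6$ and $s\in H^0(kL)$, the differential $ds$ has a unique lift $Ds\in H^0(\Ec(kL))$. If $ss'$ has degree at most $6$, then $D(ss')=sDs'+s'Ds$.
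\end{proposition}

\begin{proof}
On a septic, the conormal sequence $0\to\Oc(-7)\to\Oc(-1)^4\to\widehat\Omega\to0$ of the cone does not split, since $\Hom(\Oc(-1),\Oc(-7))=0$. So the finite $\Oc_T$-module $\Ext^1(\widehat\Omega_{\Xc/T},\Lc^{-7})$ has positive rank. Choose a class that is not divisible by a uniformizer $t$ at $0$, and restrict the corresponding extension to $X$. The first map stays injective, because it is injective on the smooth locus.

A retraction $\Ec\to\Oc_X(-7L)$ defined off a finite set extends over $X$ by normality. The class would then vanish in $\Ext^1(\widehat\Omega_{\Xc/T},\Lc^{-7}|_X)$, and so be divisible by $t$.

For $k\le6$ we have $H^0((k-7)L)=H^1((k-7)L)=0$. This gives existence and uniqueness of $Ds$. The Leibniz rule follows from uniqueness.
\end{proof}

\section{Base points on limits of septic surfaces}\label{sec:cases}

We now reduce Theorem~\ref{B} to a list of cases and exclude all but one. On $S$, write $|L|=|M|+F$ with $F$ the fixed part, and let $\varphi$ be the map defined by $|L|$. The curves of $L$-degree zero are the $(-2)$-curves. By adjunction, every divisor $\Gamma$ satisfies $\Gamma^2\equiv L\cdot\Gamma\pmod 2$.

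\begin{lemma}\label{list}
If $|L|$ has a base point, then one of the following holds.
\begin{enumerate}
\item $\varphi$ has degree $3$ onto a quadric, $F=0$, and there is one base point, which is simple.
\item $\varphi$ has degree $2$ onto a surface of degree at most $3$, and $L\cdot F=0$.
\item $\varphi$ has degree $2$ onto a quadric, $|M|$ is base point free, and $L\cdot M=6$.
\item $M=3C$, where $|C|$ is a base point free pencil of genus $4$ curves with $L\cdot C=2$, and $F$ is a smooth rational bisection.
\item $M=3C$ as in (4), and $F=2\Sigma+A$. Here $\Sigma$ is a section and a $(-2)$-curve, and $A$ is contained in fibers.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\varphi$ has degree $\mu$ onto a surface of degree $e\ge2$. Since there are base points, $e\mu\le6$. A surface birational to one of degree at most 6 has $p_g\le10$, so $\mu\ge2$ and $M^2\ge e\mu\geq4$.

If $L\cdot F>0$, then $L\cdot M\le6$. The Hodge index inequality $7M^2\le(L\cdot M)^2$ and parity give $L\cdot M=6$ and $M^2=4$. This is (3). If $L\cdot F=0$ and $\mu=2$ we are in (2). If $L\cdot F=0$ and $\mu=3$, then $6\le M^2=7+F^2$. A nonzero $F$ would have $F^2\le-2$, so we are in (1).

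Now suppose the image is a curve. Since $q=0$, we have $M=kC$ for a pencil $|C|$ with irreducible general member, and $k\ge3$. Then $1\le L\cdot C\le2$, and the Hodge index theorem gives $C^2=0$. By parity $L\cdot C=2$. Hence $k=3$, $C$ has genus 4, and
\[
L\cdot F=1,\qquad C\cdot F=2,\qquad F^2=-5.
\]
If every $(-2)$-curve lies in a fiber, then $F$ has degree zero on all of them, so it is the pullback of a Cartier divisor on $X$. That divisor has degree 1 and arithmetic genus 0. It is therefore a smooth rational curve, $X$ is smooth along it, and we are in (4).

Otherwise, let $\Sigma$ be a horizontal $(-2)$-curve, with coefficient $m$ in $F$. Then $0=L\cdot\Sigma\ge3C\cdot\Sigma-2m$ and $mC\cdot\Sigma\le2$. So $m=2$ and $C\cdot\Sigma=1$, which is (5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Each case of Lemma~\ref{list} is excluded below, as follows.
\[
\begin{array}{c|l}
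\text{Case}&\text{Excluded by}\\\hline
(1)&\text{Lem.~\ref{triple}}\\
(2),\ (3)&\text{Lem.~\ref{double}}\\
(4),\ (5)\text{ with $C$ hyperelliptic}&\text{Lem.~\ref{hyperelliptic}}\\
(4)\text{ with $C$ nonhyperelliptic}&\text{Lem.~\ref{bisection}}\\
(5)\text{ with $C$ nonhyperelliptic}&\text{Prop.~\ref{trigonal}}
\end{array}
\]
So $|L|$ is base point free. As 7 is prime, $\varphi$ is birational onto a surface of degree 7. A general hyperplane section of the image has degree 7 and geometric genus 15, so it is a smooth plane curve. The image is therefore a normal septic in $\PP^3$. The finite birational map from $X$ to it is an isomorphism. Thus $P_7$ is closed.

To see that it is open, take a small deformation of some $X\in P_7$. The total space retracts onto $X$. By the Kummer sequence, its relative canonical bundle has a cube root. This root restricts to $\Oc_X(1)$, as $\Pic(X)$ has no torsion. Since $H^1(\Oc_X(1))=0$, the four sections extend and embed the nearby fibers as septics.
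\end{proof}

\begin{lemma}\label{triple}
Case (1) does not occur.
\end{lemma}

\begin{proof}
Here $h^0(L)=4$, so every section of $L$ extends to $\Lc$. A general member of $|L|$ is a smooth curve in the smooth locus of $X$, and hence a smooth limit of plane septics. By \cite[Thm.~E]{DS} such a limit is planar, so it has gonality 6. But $\varphi$ makes it a triple cover of a conic.
\end{proof}

\subsection{Limits with an involution}

In cases (2) and (3), and in cases (4) and (5) when the general $C$ is hyperelliptic, $S$ has a birational involution $\sigma$ whose quotient has $p_g=0$. It is biregular because $S$ is minimal of general type. Let $n$ be the number of its isolated fixed points.

Since $\Pic(S)$ has no torsion, $\sigma^*L\cong L$. Linearize $L$ so that the action on $3L$ is minus the natural action on $K_S$. Then $\sigma$ acts trivially on $H^0(3L)$. By taking cubes, it also acts trivially on $H^0(L)$. It acts on the fiber of $L$ by $+1$ along fixed curves and by $-1$ at isolated fixed points. In particular, isolated fixed points are base points of $|L|$.

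\begin{lemma}\label{five}
We have $n\ge5$. If $\chi^+$ denotes the invariant part of the Euler characteristic, then
\[
\chi^+(L)-2\chi^+(\Oc_S)+\chi^+(-L)=\frac{7-n}2.
\]
\end{lemma}

\begin{proof}
Let $R$ be the union of the fixed curves. By the holomorphic Lefschetz formula \cite{AS}, the trace of $\sigma$ on $\sum(-1)^iH^i(kL)$ is
\[
\frac{(-1)^kn+(2k-3)L\cdot R}{4}.
\]
The second difference of this at $k=0$ is $-n$, while that of $\chi(kL)$ is $7$. This proves the formula and shows that $n$ is odd. For $k=0$ the trace is $1-p_g=-19$, so $n=3L\cdot R-76$. Therefore $n\equiv5\pmod6$.
\end{proof}

\begin{lemma}\label{double}
Cases (2) and (3) do not occur.
\end{lemma}

\begin{proof}
In case (2), two general sections $s,s'$ of $L$ cut out a finite scheme $\Gamma\subset X$. By the Koszul complex and Lemma~\ref{five}, the invariant part of $H^0(L|_\Gamma)$ has dimension $(7-n)/2\le1$. But $H^1(-L)=0$, so it contains $H^0(L)/\langle s,s'\rangle$, which has dimension at least 2.

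In case (3), blow up the isolated fixed points and divide by $\sigma$. We obtain a smooth surface $W$ with disjoint $(-2)$-curves $E_1,\dots,E_n$. The pullback of $L$ minus the exceptional curves descends to $W$. So $L$ descends to a $\QQ$-divisor class $P$ with
\[
P\equiv\tfrac12\textstyle\sum E_i\pmod{\Pic(W)},\qquad P^2=\tfrac72.
\]
The map $\varphi$ induces a birational morphism from $W$ to the quadric which contracts each $E_i$. It factors through the minimal resolution $Q$ of the quadric. Let $e_j$ be the total transforms of the exceptional curves of the blow-ups in $W\to Q$. Write $P=P_0-\sum m_je_j$, with $P_0$ pulled back from $Q$. The hyperplane class $H$ has $H^2=2$ and $H\cdot P_0=3$. So $P_0^2\le9/2$, and $\sum m_j^2\le1$.

At most one $E_i$ is not contracted in $Q$. If there is one, it is the total transform of the $(-2)$-curve of $Q$, so it is orthogonal to every $e_j$. Each of the others has class $e_j-e_l$. These pairs of indices are disjoint, because the curves are. So at least $2(n-1)$ of the $m_j$ lie in $\frac12+\ZZ$. This gives $n\le3$, contradicting Lemma~\ref{five}.
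\end{proof}

\subsection{Limits with a pencil}

We first describe the reducible fiber in case (5). Let $S'$ be the contraction of the $(-2)$-curves in fibers, and let $\pi\colon S'\to\PP^1$ be the fibration.

\begin{lemma}\label{fiber}
In case (5), $S'$ is smooth along $\Sigma$, and $A$ descends to an integral Cartier divisor on $S'$. It lies in a fiber $A+B$ with $B$ integral, $A\cdot\Sigma=1$ and $B\cdot\Sigma=0$. The curves $A$ and $B$ have arithmetic genus $2$ and meet transversely at one point $o$. We have $L\cdot A=L\cdot B=1$ and $\omega_B\cong 2L|_B$. All other fibers are integral.
\end{lemma}

\begin{proof}
From $L\cdot\Sigma=0$ and $L\cdot A=1$ we get $A\cdot\Sigma=1$ and $A^2=-1$. If a vertical $(-2)$-curve $\Theta$ met $\Sigma$, then $A\cdot\Theta=-2$ and $(A-\Theta)^2=1$. This is impossible for a vertical divisor. So these curves miss $\Sigma$ and are orthogonal to $A$. Thus $A$ descends to a Cartier divisor.

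On $S'$ every vertical curve has positive $L$-degree, so $A$ and the residual divisor $B$ are integral. Also $A\cdot B=-A^2=1$. The genera follow from adjunction. So does the formula for $\omega_B$, since $L|_B=\Oc_B(o)$ and $\Oc_B(B)=\Oc_B(-o)$. In any other fiber, the component meeting $\Sigma$ already has $L$-degree 2.
\end{proof}

\begin{lemma}\label{hyperelliptic}
In cases (4) and (5), the general $C$ is not hyperelliptic.
\end{lemma}

\begin{proof}
Otherwise there are $n\ge5$ isolated fixed points, all on $F$. In case (4) they are fixed points of a nontrivial involution of $F\cong\PP^1$, so $n\le2$.

In case (5), the section $\Sigma$ is fixed pointwise, so it contains no isolated fixed point. Linearize the line bundle of each invariant divisor by its canonical section. At an isolated fixed point, $\sigma$ acts by $-1$ on $L$ and by $+1$ on $\Oc(A+B)=\Oc(C)$. So it acts by $-1$ on both $\Oc(A)$ and $\Oc(B)$. The point lies on both curves, and $n\le1$.
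\end{proof}

\begin{lemma}\label{bisection}
Case (4) does not occur.
\end{lemma}

\begin{proof}
On a general fiber, $h^0(L|_C)=1$ by Lemma~\ref{hyperelliptic}. By Riemann--Roch $h^0(2L|_C)=2$. Consider the restriction $H^0(2L)\to H^0(2L|_F)\cong\CC^3$. Its kernel is $H^0(6C+F)=H^0(6C)$, which has dimension 7. Further restriction to the two points $F\cap C$ has rank at most $h^0(2L|_C)-h^0(L|_C)=1$, so the map is not onto. Hence $h^0(2L)\le9$, contrary to \eqref{numerics}.
\end{proof}

\section{On limits of septic surfaces with a trigonal pencil}\label{sec:trigonal}

The remaining case is realized by actual surfaces.

\begin{example}\label{fake}
In $\PP(1,1,6,10)$, with coordinates $u,v,y,z$, consider the degree 30 forms whose monomials have weight at least 10 when $u,v,y,z$ are given the weights $1,0,2,5$. A general one defines a surface with a node and one other singular point, $[0:1:0:0]$. The $(1,2,5)$ weighted blow-up resolves this point. Its exceptional curve $B$ has genus 2 and $B^2=-1$.

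Let $H$ be the pullback of $\Oc(1)$ and set $L=4H-B$. Then $K=12H-3B=3L$ and $L^2=7$. Counting monomials gives $h^0(kL)=4,10,20$ for $k=1,2,3$. The singular point has geometric genus 4, so $\chi(\Oc)=25-4$ and $q=0$. The sections of $L$ are $u$ times the cubics in $u,v$. So $L$ is nef, and we are in case (5).
\end{example}

Here we must use the degeneration itself.

\begin{proposition}\label{trigonal}
Case (5) does not occur.
\end{proposition}

Assume that it does. We work on $S'$, with the notation of Lemma~\ref{fiber}. Let $u,v$ be a basis of $H^0(C)$ with $(u=0)=A+B$. Let $x\in H^0(L-3C)$ define $2\Sigma+A$. On a general fiber set $p=\Sigma\cap C$, so that $L|_C=2p$ and $K_C=6p$.

\begin{lemma}\label{sections}
The Weierstrass semigroup of $p$ is generated by $3$ and $5$. There are sections $y\in H^0(2L-2C)$ and $z\in H^0(3L-2C)$ with the following properties.
\begin{enumerate}
\item Near $\Sigma$, the divisors of $y$ and of $z$ are both equal to $\Sigma$.
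\item The restrictions of $x^2v^4$ and $y$ to $B$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter $\pi_*(kL)$ by order of vanishing along $\Sigma$. The graded piece of order $j$ embeds in $(kL-j\Sigma)|_\Sigma=\Oc_{\PP^1}(2j)$. It is nonzero exactly when $j$ is a vanishing order of $|2kp|$ at $p$. The piece of order $2k$ is $\pi_*\Oc(3kC+kA)=\Oc(3k)$.

Take $k=2$. By Lemma~\ref{hyperelliptic} we have $h^0(2p)=1$ and $h^0(4p)=2$, so there is one more piece, of order $j\le1$. Since $h^0(2L)\ge10$, it has order 1 and is all of $\Oc(2)$. In particular $h^0(3p)=2$. With $K_C=6p$ this determines the semigroup. Twisting by $\Oc(-2)$ and using $H^1(\Oc(4))=0$, we lift a generator of this piece to the section $y$.

For $k=3$ the orders are $6,3,1,0$. The pieces are $\Oc(9)$ and $\Oc(a_j)$ with $a_j\le 2j$, for $j=3,1,0$. If $a_3=6$, then some section of $3L|_A=\omega_A(o)$ vanishes to order exactly 3 at $\Sigma\cap A$. This is impossible, since $\omega_A(o)$ has degree 3 and has $o$ as a base point. So $a_3\le5$, and $p_g=20$ forces $(a_3,a_1,a_0)=(5,2,0)$. We obtain $z$ from the piece of order 1 as before. This proves (1).

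If $y-\lambda x^2v^4$ vanished on $B$, then $x(y-\lambda x^2v^4)/u$ would be a section of $3L-6C$ of order 3 along $\Sigma$. That contradicts $a_3=5$, which proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{trigonal}]
We split the sequence of Proposition~\ref{extension} off a finite set. Let $U$ be the smooth locus of $X$. It is the complement of finitely many points in $S'\setminus\Sigma$. Set
\[
x_i=xu^{3-i}v^i\in H^0(L),\qquad y_i=yu^{2-i}v^i\in H^0(2L),\qquad z_i=zu^{2-i}v^i\in H^0(3L).
\]
Write $\Dlog s=Ds/s$ and $\theta=\Dlog x_1-\Dlog x_0$.

\smallskip
\emph{Step 1: a subsheaf of rank $3$.} Let $s$ be a nonzero section of $kL-cC$ with $k\le5$ and $c\ge1$. Let $m$ be a monomial of degree $c-1$ in $u,v$. The relation $x_0\cdot smv=x_1\cdot smu$ has degree at most 6, so
\begin{equation}\label{theta}
\Dlog(smv)-\Dlog(smu)=\theta.
\end{equation}
Let $\Fc\subset\Ec|_U$ be the saturated subsheaf generically spanned by $\Dlog x_0$, $\Dlog y_0$ and $\theta$. By \eqref{theta} it contains all $Dx_i$ and $Dy_i$, up to twist. It has rank 3, because $x_0,x_1,y_0$ are algebraically independent.

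For $s$ as above, define $\partial s$ to be the image of $D(sm')/m'$ in $(\Ec/\Fc)(kL-cC)$, where $m'$ is a monomial of degree $c$. By \eqref{theta} this does not depend on $m'$. Since $u$ and $v$ have no common zero, $\partial s$ is regular on $U$. Within the range $k\le5$, the operator $\partial$ is linear, commutes with multiplication by $u$, $v$ and $x$, and kills monomials in $u,v,x,y$.

Consider the rational section
\[
\rho=xyuv\,\Dlog x_0\wedge\theta\wedge\Dlog y_0
\]
of $(\det\Fc)(3L-3C)$. By \eqref{theta} it equals, up to sign, each of
\[
\frac{Dx_0\wedge Dx_1\wedge Dy_0}{xu^6},\qquad
\frac{Dx_2\wedge Dx_3\wedge Dy_2}{xv^6},\qquad
\frac{Dx_3\wedge Dy_1\wedge Dy_2}{yv^5}.
\]
The first two show that $\rho$ is regular off $A$. The third shows that it has no pole along $A$, as $y|_A\neq0$ by Lemma~\ref{sections}(1). So $\rho$ is regular on $U$. Since $\det\Ec|_U=-4L$, we get
\[
J=\rho\wedge\partial z\in H^0(U,2L-5C)=H^0(U,3A+B).
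\]

\emph{Step 2: $J$ vanishes.} On the genus 2 curve $B$ we have $h^0(3L|_B)=2$ and $h^0(4L|_B)=3$. By Lemma~\ref{sections}(2), both spaces are spanned by monomials in $x,y,v$. Subtracting a combination of $x^3v^7$ and $xyv^3$ from $z$, we may assume that $z$ vanishes on $B$. This affects neither $\partial z$ nor Lemma~\ref{sections}(1). Then
\[
z'=xz/u\in H^0(4L-6C).
\]
In the same way, there is a combination $\psi$ of $x^4v^8$, $x^2yv^4$ and $y^2$ such that $v^2z'-\psi$ vanishes on $B$. Then
\[
z''=x(v^2z'-\psi)/u\in H^0(5L-8C).
\]
By Step 1, $\rho\wedge\partial z''=(xv/u)^2J$ is regular. So $J$ vanishes to order at least 2 along $B$. If $J\ne0$, then $3A-B$ is linearly equivalent to an effective divisor on $X$. But on $X$ the curve $A$ has self-intersection $(A+\frac12\Sigma)^2=-\frac12$, so $3A$ does not move. Hence $J=0$, and each $Dz_i$ lies in $\Fc(3L)$.

\smallskip
\emph{Step 3: the splitting.} We claim that the differentials of the $x_i,y_i,z_i$ generate $\widehat\Omega$ at the generic point of every curve. Away from $A$, some $x_i$ is nonzero and ratios of the $x_i$ give a coordinate on the base of $\pi$. Generically along $A$ the same holds for the $y_i$. So it suffices to find, among the degree zero rational functions of these sections, a coordinate along the fibers.

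On a general fiber, $y/x^2$ and $z/x^3$ have poles of orders 3 and 5 at $p$ and no other poles. They generate the coordinate ring of $C\setminus p$. This handles all horizontal curves. The function $y/x^2$ is nonconstant on each integral fiber and on $B$, and $z^2/y^3$ is nonconstant on $A$. All three statements follow from Lemma~\ref{sections}, and they handle the vertical curves.

Thus $\Fc\to\widehat\Omega$ is surjective off a finite set. Both sheaves have rank 3, so it is an isomorphism there. This contradicts Proposition~\ref{extension}.
\end{proof}

\section{On limits with a smooth curve section}\label{sec:curves}

It remains to prove Theorem~\ref{C}. We use the following result of DeVleming and Stapleton \cite[Cor.~3.7]{DS}. Let $Y$ be an S2 variety whose nonnormal locus lies in a union of two divisors $F_1\cup F_2$. Then over every point of $F_1\cap F_2$, the divisorial parts of their preimages meet in the normalization.

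Let $\Xc\to T$ be a smooth projective family with central fiber $X$, whose other fibers are hypersurfaces of degree $d\geq2$ and dimension $n\ge3$. The hyperplane bundle specializes to a line bundle $L$. By the Lefschetz theorem $\Pic(X)=\ZZ L$, so \emph{every member of $|L|$ is integral}. Let $V\subset H^0(L)$ be the $(n+2)$-dimensional space of limits of linear forms. Let $\varphi\colon X\dashrightarrow\PP^{n+1}$ be the map it defines, and let $\Zc\subset\PP^{n+1}\times T$ be the corresponding family of hypersurfaces.

\begin{proposition}\label{free}
If $n-1$ members of $V$ cut out a smooth curve, then $V$ is base point free.
\end{proposition}

\begin{proof}
General members $x_3,\dots,x_{n+1}$ also cut out a smooth curve, which is connected. By Kodaira vanishing, they span the sections of $L$ that vanish on it. So the base locus is finite, and $\varphi$ is generically finite onto a nondegenerate hypersurface $Q$.

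Suppose $P$ is a base point. Complete $t,x_3,\dots,x_{n+1}$ to local coordinates on $\Xc$ by a function $w$. On $X$ the base ideal is $\mathfrak b=(x_3,\dots,x_{n+1},w^m)$ for some $m$. It has $n$ generators, so two independent members of $V$ lie in $\mathfrak m_P\mathfrak b$. They define a linear space $\Pi_P$ of codimension 2. The limit of $\varphi$ along any curve through $P$ lies in $\Pi_P$.

We claim that no divisor $E$ over $\Xc$ centered at $P$ maps onto $Q$. Complete the $x_j$ to a basis so that
\[
x_i=a_i(w,t)+\sum_{j\ge3}b_{ij}x_j,\qquad b_{ij}(P)=0\qquad(i=0,1,2).
\]
If $E$ mapped onto $Q$, all the $x_j$ would have the same order along $E$. Then $[x_0:x_1:x_2]=[a_0:a_1:a_2]$ on $E$. A valuation centered at the closed point of $\CC[[w,t]]$ has residual transcendence degree at most 1. So $x_0,x_1,x_2$ would map $X$ onto a plane curve of degree at least 2. A general member of their span would then be reducible, which proves the claim.

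Therefore $Q$ has multiplicity $\deg\varphi$ in $\Zc_0$. As there are base points, $\deg\varphi\cdot\deg Q<d$. So the union $B=(g=0)$ of the other components of $\Zc_0$ is nonempty.

Let $\Pi$ be a general plane and let $Y=\Zc\cap(\Pi\times T)$. This is an S2 surface, smooth away from its central fiber. It is birational to a smooth family of curves $\Cc\subset\Xc$. By the multiplicity count, the transform of $\Cc_0$ is the only curve over $Q\cap\Pi$ in the normalization $Y^\nu$. By the result quoted above, it meets another component of the central fiber over each point of $Q\cap B\cap\Pi$. Away from the base points, $\Cc\dashrightarrow Y^\nu$ is a quasi-finite birational morphism, hence an open immersion. So these meeting points come from base points. Since $Q\cap B$ has pure codimension 2 and $\Pi$ is general,
\[
Q\cap B\subset\bigcup_P\Pi_P.
\]
Now $g$ restricts to a nonzero section of a positive multiple of $L$. Any component of its divisor on $X$ is mapped into $Q\cap B$, hence into some $\Pi_P$. It then lies in two distinct members of $|L|$, which is impossible.
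\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Proposition~\ref{free}, $\varphi$ is a finite morphism. As $d$ is prime and $Q$ is nondegenerate, $\varphi$ is birational and $Q$ has degree $d$. Since $K_X=(d-n-2)L$ is the pullback of $\omega_Q$, the conductor is trivial. So $\varphi$ is an isomorphism onto $Q$.
\end{proof}

\end{document}
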